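# Modular representations as a categorical centre

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $G$ be a connected reductive group over an algebraic closure of $\mathbf F_p$, with Weyl group $W$, and let $F:G\to G$ be a Frobenius map. Lusztig [L1] proved that, over $\bar{\mathbf Q}_\ell$, the unipotent representations of $G^F$ belonging to a two-sided cell form the twisted centre of a semisimple monoidal category attached to that cell. He treated the other representations in [L2]. The monoidal category does not involve $F$, which enters only through the twist.

Now let $k$ be an algebraic closure of $\mathbf F_\ell$, where $\ell\ne p$. Lusztig's proof uses weights, the decomposition theorem and orthogonality relations for ordinary characters. None of these is available over $k$. We show that a theorem of the same form nevertheless holds for all simple $kG^F$-modules.

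To each $W$-orbit $\mathfrak o$ of Kummer local systems on the maximal torus is attached a monoidal category $\mathcal S_{\mathfrak o}$ of tilting sheaves with coefficients in $k$ (see 5.1). Its indecomposable objects fall into two-sided cells, which depend on $\ell$. For each cell $\mathbf c$ we construct a finite multitensor category $\mathcal J_{\mathbf c}$, which is independent of $F$. We do not require it to be semisimple. If $\mathbf c$ is $F$-stable, then $F$ determines an autoequivalence $\phi$ of $\mathcal J_{\mathbf c}$. Our main result (Theorem 5.4) gives a bijection

$$\operatorname{Irr}(kG^F)\ \longleftrightarrow\ \bigsqcup_{\mathfrak o,\mathbf c}\operatorname{Irr}\mathcal Z_\phi(\mathcal J_{\mathbf c}).\tag{a}$$

Here $\mathfrak o$ and $\mathbf c$ run over the $F$-stable orbits and cells, and $\mathcal Z_\phi$ is the $\phi$-twisted centre. There is no condition on $\ell\neq p$, on $p$, or on the centre of $G$.

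The bijection comes from an equivalence between $\mathcal Z_\phi(\mathcal J_{\mathbf c})$ and a subquotient of the category of $kG^F$-modules. Thus the irreducible Brauer characters are partitioned into families, one for each $F$-stable cell. Each family is nonempty and is the set of simple objects of an indecomposable exact module category over the centre of $\mathcal J_{\mathbf c}$. For $G^{F^s}$ these categories depend periodically on $s$ (Theorem 6.1). This is the modular counterpart of the independence of $s$ in [L1].

**0.2.** The standard labellings of simple $kG^F$-modules pass through ordinary characters. They use basic sets [GH] and unitriangular decomposition matrices [BDT], under hypotheses on $\ell$ and $p$. The bijection (a) makes no use of ordinary characters.

The use of centres in this subject goes back to [BFO] and [BN]. The description of representations of $G^F$ as a categorical trace of Frobenius is due to Eteve [E1], [E2]; see also [GRV]. Reeves [R] uses the trace to obtain families in characteristic $0$. Eteve's results, recalled in 5.1, are our only geometric input.

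What we add is the passage from the whole trace to individual cells, in any characteristic. This is Theorem 4.2 together with Propositions 1.4 and 1.6. It holds for any rigid monoidal category with finitely many indecomposable objects, and is modelled on the Clifford–Munn–Ponizovskii classification of simple modules of a finite semigroup. Two of its ingredients come from 2-representation theory. Lemma 2.1 is a form of a theorem of Kildetoft, Mackaay, Mazorchuk and Zimmermann [KMMZ]. Proposition 4.1 is a form of the double centralizer theorem of [MMMTZ1]. We prove both in the form needed. The argument for the invariance of the centre in 4.2 follows Etingof and Ostrik [EO].

The result has limits. We do not compute the categories $\mathcal J_{\mathbf c}$ in terms of finite groups, as can be done in characteristic $0$. Nor do we determine decomposition numbers.

**0.3. Notation.** In §§1–4, $k$ is any algebraically closed field. Categories and functors are $k$-linear. For an additive category $\mathcal C$, let $\operatorname{mod}\mathcal C$ be the category of contravariant functors from $\mathcal C$ to finite dimensional vector spaces.

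We call $\mathcal C$ *finitary* if it is Krull–Schmidt, with finitely many indecomposable objects up to isomorphism and finite dimensional Hom spaces. Then $\operatorname{mod}\mathcal C$ is a finite abelian category whose projective objects form $\mathcal C$. A morphism in a Krull–Schmidt category is *radical* if none of its components between indecomposable summands is an isomorphism. We write $\operatorname{add}X$ for the category of summands of finite sums of copies of $X$.

The duals $X^\vee$, ${}^\vee X$ in a rigid monoidal category are normalized by the adjunctions

$$(X^\vee\otimes-)\dashv(X\otimes-)\dashv({}^\vee X\otimes-).$$

Then $-\otimes{}^\vee X$ is left adjoint to $-\otimes X$. A *tensor ideal* is an ideal of morphisms stable under tensoring with objects on both sides.

Let $\mathcal M$ be a bimodule category over a monoidal category $\mathcal S$, and let $\phi$ be a monoidal autoequivalence of $\mathcal S$. As in [L1, 6.2], an object of $\mathcal Z_\phi(\mathcal M)$ is an object $M\in\mathcal M$ with isomorphisms

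$$e_X:\phi(X)\cdot M\to M\cdot X\qquad(X\in\mathcal S),$$

natural in $X$ and such that $e_{X\otimes Y}=(e_X\cdot Y)(\phi(X)\cdot e_Y)$. We call $e$ a *half braiding*. We omit $\phi$ when it is the identity.

### Contents

1. The cell of a simple central object.
2. A splitting lemma.
3. The category $\mathcal J_{\mathbf c}$.
4. Comparison of twisted centres.
5. Representations of $G^F$.
6. Dependence on the Frobenius map.

## 1. The cell of a simple central object

**1.1.** Until the end of §4 we fix a rigid monoidal Krull–Schmidt category $\mathcal S$ and a monoidal autoequivalence $\phi$ of $\mathcal S$. We assume that $\mathcal S$ has finitely many indecomposable objects $B_x$ up to isomorphism, and that each local ring $\operatorname{End}(B_x)$ has residue field $k$. The Hom spaces may be infinite dimensional and the unit may be decomposable.

Write $x\preceq y$ if $B_x$ is a summand of $X\otimes B_y\otimes Y$ for some $X,Y$. The equivalence classes of this preorder are the *(two-sided) cells*. Any $X$ is a summand of $X\otimes X^\vee\otimes X$, and $X^\vee$ is a summand of $X^\vee\otimes X\otimes X^\vee$. Hence duality preserves each cell.

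**1.2.** Let $\mathbf c$ be a cell. Call $f:X\to Y$ *$\mathbf c$-null* if no composite $B_x\to X\xrightarrow{f}Y\to B_x$ with $x\in\mathbf c$ is invertible. The $\mathbf c$-null morphisms form an ideal, of finite codimension in each Hom space.

Let $\mathcal I_{\mathbf c}$ be the set of $f$ such that $X\otimes f\otimes Y$ is $\mathbf c$-null for all $X,Y$. This is a tensor ideal. It suffices to test indecomposable $X,Y$, so $\mathcal I_{\mathbf c}$ also has finite codimension in each Hom space. Therefore

$$\mathcal S_{\mathbf c}=\mathcal S/\mathcal I_{\mathbf c}$$

is a finitary rigid monoidal category. Its indecomposable objects are the $B_y$ with $\mathbf c\preceq y$; the other $B_y$ become zero.

Put $E=\bigoplus_{x\in\mathbf c}B_x$ and $\mathcal P=\operatorname{add}E\subset\mathcal S_{\mathbf c}$. Then $\mathcal P$ is stable under duality and under tensoring on either side with objects of $\mathcal S_{\mathbf c}$. In $\mathcal S_{\mathbf c}$ we have:

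(a) *If $x,x'\in\mathbf c$, then $B_{x'}$ is a summand of $E\otimes B_x\otimes E$.*

(b) *If $g\neq0$ is a morphism in $\mathcal P$, then $E\otimes g\otimes E$ is not radical.*

For (a), let $B=B_{x'}$ be a summand of $X\otimes B_x\otimes Y$. Since $B$ is a summand of $B\otimes B^\vee\otimes B\otimes B^\vee\otimes B$, it is a summand of

$$(B\otimes B^\vee\otimes X)\otimes B_x\otimes(Y\otimes B^\vee\otimes B).$$

The two objects in brackets lie in $\mathcal P$.

For (b), some $X\otimes g\otimes Y$ has the identity of a $B_x$, $x\in\mathbf c$, as a direct summand. By (a), $E\otimes X\otimes g\otimes Y\otimes E$ is not radical. Again $E\otimes X$ and $Y\otimes E$ lie in $\mathcal P$.

**1.3.** The category $\operatorname{mod}\mathcal S$ is an $\mathcal S$-bimodule category, with the exact actions

$$(X\cdot M)(Z)=M(X^\vee\otimes Z),\qquad (M\cdot X)(Z)=M(Z\otimes{}^\vee X).\tag{a}$$

Hence $\mathcal Z_\phi(\operatorname{mod}\mathcal S)$ is abelian, and its objects have finite length.

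For a tensor ideal $\mathcal I$ and $M\in\operatorname{mod}\mathcal S$, let $\mathcal IM$ be the subfunctor of $M$ spanned by the images of the maps $M(f)$, $f\in\mathcal I$. We show that

$$\mathcal I(X\cdot M)=X\cdot\mathcal IM,\qquad \mathcal I(M\cdot X)=\mathcal IM\cdot X.\tag{b}$$

The inclusion $\mathcal I(X\cdot M)\subset X\cdot\mathcal IM$ holds because $X^\vee\otimes f\in\mathcal I$ for $f\in\mathcal I$. Conversely, let $g:X^\vee\otimes Z\to Y$ be in $\mathcal I$. Its adjoint $g':Z\to X\otimes Y$ is in $\mathcal I$, and $g=(\mathrm{ev}\otimes Y)(X^\vee\otimes g')$. So the image of $M(g)$ lies in that of $(X\cdot M)(g')$. The second equality is proved in the same way.

By (b), a half braiding on $M$ restricts to one on $\mathcal IM$. Thus

(c) *if $M\in\mathcal Z_\phi(\operatorname{mod}\mathcal S)$ is simple, then $\mathcal IM$ is $0$ or $M$, for every tensor ideal $\mathcal I$.*

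**Proposition 1.4.** *Let $M\in\mathcal Z_\phi(\operatorname{mod}\mathcal S)$ be simple. There is a unique cell $\mathbf c$ such that $\mathcal I_{\mathbf c}M=0$ and $M(B_x)\ne0$ for some $x\in\mathbf c$. We have $\mathbf c\preceq y$ whenever $M(B_y)\neq0$. Moreover $\phi(\mathbf c)=\mathbf c$.*

Choose $\mathbf c$ minimal among the cells containing some $x$ with $M(B_x)\ne0$. Let $\mathcal K$ be the tensor ideal of morphisms which factor through a sum of objects $B_y$ with $y\preceq\mathbf c$. Then $\mathcal KM\neq0$, so $\mathcal KM=M$ by 1.3(c).

Suppose that $\mathcal I_{\mathbf c}M\ne0$. Then $M=\mathcal I_{\mathbf c}M=\mathcal I_{\mathbf c}\mathcal KM$. By minimality, $M(B_y)=0$ for $y\prec\mathbf c$. So $V=\bigoplus_{x\in\mathbf c}M(B_x)$ is spanned by the images of the maps $M(f)$, where $f:B_x\to B_{x'}$ is in $\mathcal I_{\mathbf c}$ and $x,x'\in\mathbf c$. These morphisms lie in the Jacobson radical of $\operatorname{End}(\bigoplus_{x\in\mathbf c}B_x)$. Since $V$ is finite dimensional, Nakayama's lemma gives $V=0$, a contradiction. Thus $\mathcal I_{\mathbf c}M=0$.

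If $M(B_y)\ne0$, the identity of $B_y$ is not in $\mathcal I_{\mathbf c}$, so $\mathbf c\preceq y$. This also proves uniqueness.

Finally, take $x\in\mathbf c$ with $M(B_x)\ne0$. Then $M\cdot B_x^\vee\ne0$, hence $\phi(B_x^\vee)\cdot M\ne0$. By 1.3(a), $M(B_y)\ne0$ for some $y\preceq\phi(\mathbf c)$. Hence $\mathbf c\preceq\phi(\mathbf c)$. Since $\phi$ is an automorphism of the finite poset of cells, equality holds. The proposition is proved.

We call $\mathbf c$ *the cell of $M$*.

**1.5.** Let $\mathbf c$ be any cell and put $\mathcal A=\operatorname{mod}\mathcal P$. The tensor product of $\mathcal P$ extends to a tensor product on $\mathcal A$ which is right exact in each variable. The formulas 1.3(a) define exact actions of $\mathcal S_{\mathbf c}$ on $\mathcal A$.

For $X\in\mathcal S_{\mathbf c}$, let $\bar X\in\mathcal A$ be the restriction of $\operatorname{Hom}(-,X)$ to $\mathcal P$. Choose morphisms $P_1\to P_0\to X$, with $P_i\in\mathcal P$, giving a presentation of $\bar X$. For $P,P'\in\mathcal P$ we have

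$$\operatorname{Hom}(P',P_i\otimes P)=\operatorname{Hom}(P'\otimes{}^\vee P,P_i),\qquad P'\otimes{}^\vee P\in\mathcal P,$$

and likewise with $X$ in place of $P_i$. So $P_1\otimes P\to P_0\otimes P\to X\otimes P\to0$ is exact in $\mathcal A$. It follows that $\bar X\otimes M=X\cdot M$ for all $M\in\mathcal A$. Similarly $M\otimes\bar X=M\cdot X$.

Thus $\mathcal A$ is monoidal with unit $\bar{\mathbf 1}$, and $X\mapsto\bar X$ is a monoidal functor. In particular the projective objects of $\mathcal A$ have duals.

If $\phi(\mathbf c)=\mathbf c$, then $\phi$ acts on $\mathcal S_{\mathbf c}$, $\mathcal P$ and $\mathcal A$. By right exactness, a half braiding with the objects of $\mathcal S_{\mathbf c}$ is determined by its restriction to $\mathcal P$ and extends uniquely to all objects of $\mathcal A$. So $\mathcal Z_\phi(\mathcal A)$ has the same meaning whether $\mathcal A$ is regarded as a bimodule category over $\mathcal S_{\mathbf c}$ or over itself.

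**Proposition 1.6.** *Assume that $\phi(\mathbf c)=\mathbf c$. Restriction to $\mathcal P$ identifies $\mathcal Z_\phi(\mathcal A)$ with the Serre quotient of*

$$\{M\in\mathcal Z_\phi(\operatorname{mod}\mathcal S);\ \mathcal I_{\mathbf c}M=0\}$$

*by the objects vanishing on $\mathcal P$. It gives a bijection from the simple objects of $\mathcal Z_\phi(\operatorname{mod}\mathcal S)$ with cell $\mathbf c$ to the simple objects of $\mathcal Z_\phi(\mathcal A)$.*

A tensor ideal contains the duals of its morphisms. So $\mathcal I_{\mathbf c}$ acts as zero on both sides of any $M$ with $\mathcal I_{\mathbf c}M=0$, and the displayed category is $\mathcal Z_\phi(\operatorname{mod}\mathcal S_{\mathbf c})$.

The restriction functor $j^*:\operatorname{mod}\mathcal S_{\mathbf c}\to\mathcal A$ is exact. Its left adjoint $j_!$ is the right exact extension of the inclusion $\mathcal P\subset\mathcal S_{\mathbf c}$, and $j^*j_!=\mathrm{id}$. Both functors, and the adjunction maps, commute with the two actions of $\mathcal S_{\mathbf c}$. They therefore induce an adjoint pair on twisted centres, with the same properties.

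An exact functor with a fully faithful left adjoint is a Serre quotient functor. The simple objects of a Serre quotient of a finite length category are the simple objects not killed by the quotient functor. The proposition follows.

## 2. A splitting lemma

**Lemma 2.1.** *Let $\mathcal C\ne0$ be a finitary category. Let $\Phi_1,\dots,\Phi_m$ be endofunctors of $\mathcal C$ and put $\Phi=\bigoplus_i\Phi_i$. Assume that:*

(i) *$\Phi\Phi_i\Phi\cong\bigoplus_j\Phi_j^{\oplus m_{ji}}$, with all $m_{ji}>0$;*

(ii) *if $C$ is indecomposable, every indecomposable object is a summand of $\Phi(C)$;*

(iii) *if $g\ne0$ is a morphism, then $\Phi(g)$ is not radical.*

*Then for every morphism $f$, the morphism $\Phi(f)$ is isomorphic to the direct sum of an identity and a zero morphism. Hence the right exact extension of $\Phi$ takes every object of $\operatorname{mod}\mathcal C$ to a projective object.*

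By (ii) and the Perron–Frobenius theorem, there are $\lambda>0$ and an additive real function $d$ on objects, positive on nonzero objects, such that $d(\Phi C)=\lambda d(C)$.

Any morphism $f$ is isomorphic to $\mathrm{id}_C\oplus g$ with $g$ radical, and the isomorphism class of $C$ is determined by $f$. Put $r(f)=d(C)$. The function $r$ is additive on direct sums. We have $r(\Phi^2f)=\lambda^2r(f)+r(\Phi^2g)$. By (ii) and (iii), $r(\Phi^2g)>0$ if $g\ne0$. Thus

(a) *$r(\Phi^2f)\ge\lambda^2r(f)$, with equality only if $f$ is the sum of an identity and a zero morphism.*

By (i), $\Phi^{2n+1}\cong\bigoplus_j\Phi_j^{\oplus a_j(n)}$, where the vector $(a_j(n))$ is obtained by applying the $n$-th power of the matrix $(m_{ji})$ to $(1,\dots,1)$. Let $\mu$ be the Perron–Frobenius eigenvalue of this matrix. Then $\mu^{-n}a_j(n)$ converges to some $a_j>0$. For $C\ne0$ we obtain

$$\mu^{-n}\lambda^{2n+1}d(C)=\mu^{-n}d(\Phi^{2n+1}C)\longrightarrow\sum_ja_j\,d(\Phi_jC).$$

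The limit is finite and positive, so $\mu=\lambda^2$.

We now compute the limit of $\mu^{-n}r(\Phi^{2n+3}f)$ in two ways, using first the decomposition of $\Phi^{2n+3}$ and then that of $\Phi^{2n+1}$. This gives

$$\lambda^2\sum_ja_j\,r(\Phi_jf)=\sum_ja_j\,r(\Phi^2\Phi_jf).$$

So equality holds in (a) for each $\Phi_jf$. This proves the first assertion. The second follows by applying the first to a projective presentation.

**2.2.** Fix a cell $\mathbf c$. For $x,y\in\mathbf c$ write $x\preceq_Ly$ if $B_x$ is a summand of $X\otimes B_y$ for some $X$. Let $\Gamma$ be an equivalence class which is minimal for this preorder. Then $\operatorname{add}(\bigoplus_{x\in\Gamma}B_x)\subset\mathcal P$ is stable under left multiplication by $\mathcal S_{\mathbf c}$. Let $\mathcal C_\Gamma$ be its quotient by the ideal of all $g$ such that $X\otimes g$ is radical for every $X$. Put

$$\mathcal C=\bigoplus_\Gamma\mathcal C_\Gamma,\qquad \mathcal N=\operatorname{mod}\mathcal C,$$

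the sum being over all minimal classes. Let $Q\in\mathcal C$ be the sum of the indecomposable objects. It is a projective generator of $\mathcal N$.

The category $\mathcal S_{\mathbf c}$ acts on $\mathcal N$ by the exact functors $(X\cdot N)(C)=N(X^\vee\cdot C)$. We have:

(a) *If $x,y\in\Gamma$, then $B_y$ is a summand of $E\otimes B_x$.*

Indeed, if $B_y$ is a summand of $X\otimes B_x$, then it is a summand of $(B_y\otimes B_y^\vee\otimes X)\otimes B_x$.

In particular $Q$ is a summand of $E\cdot Q$, and the exact functor $N\mapsto E\cdot N$ is faithful. Similarly, by 1.2(a), the exact functor $M\mapsto E\otimes M\otimes E$ on $\mathcal A$ is faithful.

**Proposition 2.3.** (a) *For $N\in\mathcal N$ and $M\in\mathcal A$, the objects $E\cdot N$ and $E\otimes M\otimes E$ are projective.*

(b) *In each of $\mathcal N$ and $\mathcal A$, the projective and injective objects coincide.*

We apply 2.1 to $\mathcal C_\Gamma$ and the functors $B_x\cdot-$, for $x\in\mathbf c$. Condition (i) is 1.2(a), and (ii) is 2.2(a). If $g\ne0$ in $\mathcal C_\Gamma$, then some $X\cdot g$ is not radical. Hence $(E\otimes X)\cdot g$ is not radical, which gives (iii).

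We also apply 2.1 to $\mathcal P$ and the functors $B_x\otimes-\otimes B_y$, for $x,y\in\mathbf c$. Here the conditions follow from 1.2(a),(b). This proves (a).

Let $I\in\mathcal N$ be injective. The adjunction map $I\to{}^\vee E\cdot E\cdot I$ is a monomorphism, because $E\cdot-$ is exact and faithful. It therefore splits, and its target is projective by (a). So $I$ is projective. A finite abelian category has equally many indecomposable injective and indecomposable projective objects. This proves (b) for $\mathcal N$. For $\mathcal A$ we use the functor $E\otimes-\otimes E$ and its right adjoint in the same way.

## 3. The category $\mathcal J_{\mathbf c}$

**3.1.** The action of $\mathcal P$ on $\mathcal C$ extends to an action of $\mathcal A$ on $\mathcal N$, right exact in each variable. For $X\in\mathcal S_{\mathbf c}$, the object $\bar X$ acts as $X$ does. Indeed, by 1.5 this is true on $E\cdot Q$, of which $Q$ is a summand.

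We define $\mathcal J_{\mathbf c}$ to be the category of right exact $\mathcal A$-module functors $\mathcal N\to\mathcal N$. We write these functors on the right and give $\mathcal J_{\mathbf c}$ the corresponding tensor product. Thus $\mathcal N$ is an $(\mathcal A,\mathcal J_{\mathbf c})$-bimodule category.

This construction involves only $\mathcal S$ and $\mathbf c$. If $\phi(\mathbf c)=\mathbf c$, then $\phi$ permutes the classes $\Gamma$. It therefore acts on $\mathcal N$, compatibly with its action on $\mathcal A$, and it acts on $\mathcal J_{\mathbf c}$ by conjugation.

**Lemma 3.2.** *The functor $\mathcal A\to\mathcal N$, $M\mapsto M\cdot Q$, is exact and faithful.*

Let $\Sigma$ be a short exact sequence in $\mathcal A$. By 2.3(a), $E\otimes\Sigma\otimes E$ is an exact sequence of projective objects, so it splits. Therefore $E\cdot(\Sigma\cdot(E\cdot Q))$ is exact. The functor $E\cdot-$ reflects exactness, and $Q$ is a summand of $E\cdot Q$. So $\Sigma\cdot Q$ is exact.

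If $M\ne0$, then $E\otimes M\otimes E$ is a nonzero object of $\mathcal P$. By 1.2(a) and 2.2(a), such an object does not annihilate $Q$. Since $E\cdot Q\in\operatorname{add}Q$, it follows that $M\cdot Q\ne0$.

**3.3.** For $N\in\mathcal N$ define $[Q,N]\in\mathcal A$ by

$$[Q,N](P)=\operatorname{Hom}(P\cdot Q,N).$$

The functor $[Q,-]$ is right adjoint to $M\mapsto M\cdot Q$. It is exact, because each $P\cdot Q$ is projective. It is faithful, because $E\cdot Q$ is a generator.

The natural map $M\otimes[Q,N]\to[Q,M\cdot N]$ is an isomorphism for $M\in\mathcal P$, since such an $M$ has duals. By right exactness it is an isomorphism for all $M$.

Let $A=[Q,Q]$, an algebra in $\mathcal A$. By Beck's theorem, $[Q,-]$ is an equivalence of $\mathcal A$-module categories from $\mathcal N$ to the category of right $A$-modules in $\mathcal A$. We identify these two categories, so that $Q$ becomes $A$.

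Every right $A$-module $N$ is the coequalizer of $N\otimes A\otimes A\rightrightarrows N\otimes A$. Hence any object of $\mathcal J_{\mathbf c}$ has the form $-\otimes_AD$ for an $A$-bimodule $D$, namely its value on $A$. So

(a) *$\mathcal J_{\mathbf c}$ is the monoidal category of $A$-bimodules in $\mathcal A$.*

By 3.2 and 2.3(b), the functor $M\mapsto\operatorname{Hom}(M,A)=\operatorname{Hom}(M\cdot Q,Q)$ is exact. Thus $A$ is injective. By 2.3(b) again,

(b) *$A$ belongs to $\mathcal P$; in particular it has duals.*

**Proposition 3.4.** *$\mathcal J_{\mathbf c}$ is a finite multitensor category.*

By 3.3(a),(b), it is the category of modules over an exact monad on the finite abelian category $\mathcal A$. So it is a finite abelian category. It remains to prove rigidity.

Let $H:\mathcal N\to\mathcal N$ be any $\mathcal S_{\mathbf c}$-module functor, and let $\Sigma$ be a short exact sequence in $\mathcal N$. By 2.3(a), $E\cdot\Sigma$ splits. So $E\cdot H(\Sigma)\cong H(E\cdot\Sigma)$ is exact, and therefore $H(\Sigma)$ is exact. Thus $H$ is an exact functor.

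In particular, any object of $\mathcal J_{\mathbf c}$ is exact and has a left and a right adjoint. These adjoints are $\mathcal S_{\mathbf c}$-module functors, because $\mathcal S_{\mathbf c}$ is rigid. By the previous paragraph they are exact, and so they extend to $\mathcal A$-module functors. They provide the required duals.

## 4. Comparison of twisted centres

We write $\mathcal J=\mathcal J_{\mathbf c}$. Let $\mathcal F$ be the monoidal category of right exact $\mathcal J$-module functors $\mathcal N\to\mathcal N$.

**Proposition 4.1.** *The monoidal functor $\mathcal R:\mathcal A\to\mathcal F$, $\mathcal R(M)=M\cdot-$, is an equivalence.*

Let $u:\mathcal J\to\mathcal N$ be the functor which forgets the left action of $A$. By 3.3(b) it has a right adjoint, the coinduction functor $v(N)={}^\vee A\otimes N$. Both functors are right exact. They commute with the right action of $\mathcal J$, and so do the adjunction maps. We have $uv=\mathcal R({}^\vee A)$.

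For $H\in\mathcal F$, adjunction gives

$$\operatorname{Hom}_{\mathcal F}(uv,H)=\operatorname{Hom}(u,Hu)=\operatorname{Hom}_{\mathcal N}(A,H(A)).\tag{a}$$

The middle term is the space of morphisms of $\mathcal J$-module functors $\mathcal J\to\mathcal N$. Such a morphism is the same as its value at the unit object.

Denote the last term of (a) by $U(H)$. Recall that $A=Q$ is a projective generator of $\mathcal N$. Hence $U$ preserves cokernels. It also reflects isomorphisms, because the functors in $\mathcal F$ are right exact.

For $H=\mathcal R(M)$ we have

$$U(\mathcal R(M))=\operatorname{Hom}_{\mathcal A}(\bar{\mathbf 1},M\otimes A)=\operatorname{Hom}_{\mathcal A}({}^\vee A,M).\tag{b}$$

The unit of $(u,v)$ at $A$ restricts on $\bar{\mathbf 1}$ to the coevaluation $\bar{\mathbf 1}\to{}^\vee A\otimes A$. So under (a) and (b), the map

$$\operatorname{Hom}({}^\vee A,M)\to\operatorname{Hom}(\mathcal R({}^\vee A),\mathcal R(M))$$

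induced by $\mathcal R$ is the identity. Moreover (b) equals $\operatorname{Hom}(Q,M\cdot Q)$. By 3.2, ${}^\vee A$ is therefore a projective generator of $\mathcal A$.

Since $\mathcal R$ preserves cokernels, presentations by sums of copies of ${}^\vee A$ show that $\mathcal R$ is fully faithful.

Let $H\in\mathcal F$. Choose a finite presentation of the $\operatorname{End}({}^\vee A)$-module $U(H)$. It defines an object $M\in\mathcal A$ and, by (a), a morphism $\mathcal R(M)\to H$. This morphism becomes an isomorphism after applying $U$, so it is an isomorphism. The proposition is proved.

**Theorem 4.2.** *Assume that $\phi(\mathbf c)=\mathbf c$. There is an equivalence $\mathcal Z_\phi(\mathcal A)\simeq\mathcal Z_\phi(\mathcal J_{\mathbf c})$.*

By 4.1, an object of $\mathcal Z_\phi(\mathcal A)$ is the same as a functor $H\in\mathcal F$ together with isomorphisms $\mathcal R(\phi X)H\cong H\mathcal R(X)$ in $\mathcal F$, natural and multiplicative in $X$. In other words, it is a right exact functor $H:\mathcal N\to\mathcal N$ with a twisted bimodule structure

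$$H(X\cdot N\cdot D)\cong\phi(X)\cdot H(N)\cdot D\qquad(X\in\mathcal A,\ D\in\mathcal J).\tag{a}$$

By the definition of $\mathcal J$, an object of $\mathcal Z_\phi(\mathcal J)$ is in the same way a right exact functor $H':\mathcal N\to\mathcal N$ with a twisted bimodule structure

$$H'(X\cdot N\cdot D)\cong X\cdot H'(N)\cdot\phi^{-1}(D).\tag{b}$$

The autoequivalence $\phi$ of $\mathcal N$ satisfies $\phi(X\cdot N\cdot D)\cong\phi(X)\cdot\phi(N)\cdot\phi(D)$. Therefore $H'\mapsto\phi\circ H'$ is an equivalence from the functors (b) to the functors (a). The theorem follows.

**Proposition 4.3.** *The multitensor category $\mathcal J_{\mathbf c}$ is indecomposable. If $\phi(\mathbf c)=\mathbf c$, then $\mathcal Z_\phi(\mathcal J_{\mathbf c})$ is a nonzero indecomposable exact module category over the finite tensor category $\mathcal Z(\mathcal J_{\mathbf c})$. In particular its projective and injective objects coincide, and it is semisimple if $\mathcal Z(\mathcal J_{\mathbf c})$ is semisimple.*

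A decomposition of $\mathcal J$ would give a nontrivial idempotent endomorphism of the unit of $\mathcal Z(\mathcal J)$. The equivalence 4.2 for the identity autoequivalence preserves the unit. So we would obtain such an idempotent $\epsilon$ in $\mathcal Z(\mathcal A)$.

The idempotent $\epsilon$ induces natural idempotents $\epsilon_P$ of the objects $P\in\mathcal P$, with $\epsilon_{X\otimes P\otimes Y}=X\otimes\epsilon_P\otimes Y$. Each $\epsilon_{B_x}$ is $0$ or $1$. By 1.2(a), the value is the same for all $x\in\mathbf c$. Since tensoring with $E$ is faithful, $\epsilon$ is $0$ or $1$. Thus $\mathcal J$ is indecomposable.

Consequently $\mathcal J$ and its $\phi$-twist are indecomposable, faithful, exact module categories over $\mathcal J\boxtimes\mathcal J^{\mathrm{op}}$. The category $\mathcal Z(\mathcal J)$ consists of the module endofunctors of the first. The category $\mathcal Z_\phi(\mathcal J)$ consists of the module functors from the first to the second.

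We now use the Morita theorem of [EO] (see also [EGNO, §7.12]). It states that if $\mathcal M$ is a faithful exact module category over a finite multitensor category, then $\mathcal M'\mapsto\operatorname{Fun}(\mathcal M,\mathcal M')$ is a 2-equivalence from exact module categories to exact module categories over $\operatorname{Fun}(\mathcal M,\mathcal M)$. This gives the second assertion. The last assertions hold for every exact module category [EGNO, §§7.5–7.6].

## 5. Representations of $G^F$

**5.1.** We return to the setting of 0.1, with $k=\bar{\mathbf F}_\ell$. Let $T\subset B$ be an $F$-stable maximal torus and Borel subgroup, and let $U$ be the unipotent radical of $B$. Let $\mathfrak o$ be a $W$-orbit of Kummer $k$-local systems of rank one on $T$.

Let $\mathcal H_{\mathfrak o}$ be the free-monodromic Hecke category of sheaves on $U\backslash G/U$ with coefficients in $k$ and generalized monodromy in $\mathfrak o$. We regard it as a presentable stable monoidal category, as in [E1]. Let $\mathcal S_{\mathfrak o}$ be its subcategory of free-monodromic tilting objects. For the trivial orbit these categories go back to [BY] and, with modular coefficients, to [BR].

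If $F(\mathfrak o)=\mathfrak o$, then $F$ induces a monoidal autoequivalence $\sigma$ of $\mathcal H_{\mathfrak o}$ which preserves $\mathcal S_{\mathfrak o}$. The categorical trace $\operatorname{Tr}(\sigma,\mathcal H_{\mathfrak o})$ is the colimit of the simplicial category $[n]\mapsto\mathcal H_{\mathfrak o}^{\otimes(n+1)}$. Its faces are given by convolution, the last one being

$$(X_0,\dots,X_n)\mapsto(\sigma(X_n)\otimes X_0,X_1,\dots,X_{n-1}).$$

We use the following results of Eteve [E1], [E2].

(a) *The category $\mathcal S_{\mathfrak o}$ contains the unit and is closed under convolution and under left and right duals. It is Krull–Schmidt. Its indecomposable objects $T_x$ are indexed by $x\in W\times\mathfrak o$, and their endomorphism rings have residue field $k$. They are compact generators of $\mathcal H_{\mathfrak o}$, with no morphisms of nonzero degree between them.*

(b) *The derived category of $kG^F$-modules is the direct sum of the categories $\operatorname{Tr}(\sigma,\mathcal H_{\mathfrak o})$, where $\mathfrak o$ runs over the $F$-stable orbits.*

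(c) *Under (b), suitably normalized, the canonical functor $\mathcal H_{\mathfrak o}\to\operatorname{Tr}(\sigma,\mathcal H_{\mathfrak o})$ takes each tilting object $X$ to a finitely generated projective $kG^F$-module $P(X)$.*

Let $\operatorname{Rep}_{\mathfrak o}(G^F)$ be the category of finite dimensional $kG^F$-modules in the summand of (b) indexed by $\mathfrak o$. It is a sum of blocks. For the trivial orbit it is the sum of the unipotent blocks.

By (a), $\mathcal S_{\mathfrak o}$ satisfies the assumptions of 1.1. Its cells and the categories $\mathcal J_{\mathbf c}$ are thus defined, without reference to $F$. For $F$-stable $\mathfrak o$ we put

$$\phi(X)=\sigma({}^{\vee\vee}X).$$

Including the double dual avoids choosing a pivotal structure. By 1.1, $\phi$ and $\sigma$ act in the same way on the set of cells.

**Proposition 5.2.** *Let $\mathfrak o$ be $F$-stable. For $V\in\operatorname{Rep}_{\mathfrak o}(G^F)$ put*

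$$M_V(X)=\operatorname{Hom}_{G^F}(P(X),V).$$

*Then $V\mapsto M_V$ is an equivalence $\operatorname{Rep}_{\mathfrak o}(G^F)\simeq\mathcal Z_\phi(\operatorname{mod}\mathcal S_{\mathfrak o})$.*

Write $\mathcal S=\mathcal S_{\mathfrak o}$. By 5.1(a), $\mathcal H_{\mathfrak o}^{\otimes n}$ is the derived category of contravariant functors from $\mathcal S^{\otimes n}$ to vector spaces.

The colimit defining the trace is also the limit of the same categories along the right adjoints of the transition functors. These right adjoints are restriction functors, so they are $t$-exact. Hence the trace has a $t$-structure whose heart is the limit of the hearts.

An object of this heart is a functor $M$ on $\mathcal S$ with natural isomorphisms

$$M(X\otimes Y)\cong M(\sigma(Y)\otimes X)\tag{a}$$

satisfying the cocycle condition for triple products.

The projection from the limit to its zeroth term sends a complex $V$ to $X\mapsto R\operatorname{Hom}(P(X),V)$. It is conservative. By 5.1(c), the $P(X)$ are therefore projective generators of the summand indexed by $\mathfrak o$, and the heart consists of the complexes concentrated in degree $0$. Such a $V$ is finite dimensional exactly when all the spaces $M_V(X)$ are.

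Finally, put $Y={}^\vee Z$ in (a). Since $\phi(Z)^\vee=\sigma({}^\vee Z)$, formula 1.3(a) turns (a) into an isomorphism $M\cdot Z\cong\phi(Z)\cdot M$. The cocycle condition becomes the condition for a half braiding. The proposition follows.

**5.3.** Let $\mathbf c$ be an $F$-stable cell of $\mathcal S_{\mathfrak o}$, and write $P_x=P(T_x)$.

Consider the modules $V\in\operatorname{Rep}_{\mathfrak o}(G^F)$ on which $\operatorname{Hom}_{G^F}(P(f),V)$ vanishes for all $f\in\mathcal I_{\mathbf c}$. They form a full subcategory closed under finite direct sums and subquotients. Let $\operatorname{Rep}^{\mathbf c}_k(G^F)$ be its Serre quotient by the modules $V$ such that $\operatorname{Hom}_{G^F}(P_x,V)=0$ for all $x\in\mathbf c$.

**Theorem 5.4.** *Let $G$ be any connected reductive group in characteristic $p$, let $F$ be any Frobenius map, and let $\ell\ne p$. Let $\mathfrak o$ be an $F$-stable orbit.*

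(a) *Let $V\in\operatorname{Rep}_{\mathfrak o}(G^F)$ be simple. Among the cells containing some $x$ with $\operatorname{Hom}_{G^F}(P_x,V)\ne0$, there is a least one, $\mathbf c_V$. It is $F$-stable.*

(b) *For each $F$-stable cell $\mathbf c$ there is an equivalence*

$$\operatorname{Rep}^{\mathbf c}_k(G^F)\simeq\mathcal Z_\phi(\mathcal J_{\mathbf c}).$$

*It gives a bijection from the simple $kG^F$-modules $V\in\operatorname{Rep}_{\mathfrak o}(G^F)$ with $\mathbf c_V=\mathbf c$ to the simple objects of $\mathcal Z_\phi(\mathcal J_{\mathbf c})$.*

(c) *For each $F$-stable cell $\mathbf c$, the category $\operatorname{Rep}^{\mathbf c}_k(G^F)$ is a nonzero indecomposable exact module category over $\mathcal Z(\mathcal J_{\mathbf c})$. In particular it is the module category of a finite dimensional self-injective algebra.*

We transport everything to $\mathcal Z_\phi(\operatorname{mod}\mathcal S_{\mathfrak o})$ by 5.2. Then (a) is 1.4. By 1.6, $\operatorname{Rep}^{\mathbf c}_k(G^F)$ is equivalent to $\mathcal Z_\phi(\mathcal A)$, and its simple objects are the simple modules with cell $\mathbf c$. So (b) follows from 4.2, and (c) follows from 4.3.

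Together with 5.1(b), the theorem proves 0.1(a).

**5.5.** Sections 1–4 apply equally in characteristic $0$. For Soergel bimodules over $\mathbf C$, the category of module endofunctors of a cell 2-representation is described in [MMMTZ2] in terms of Lusztig's asymptotic category. In this sense $\mathcal J_{\mathbf c}$ is a modular substitute for the category $\mathcal C^{\mathbf c}\mathcal B^2$ of [L1]. We have not used this comparison.

## 6. Dependence on the Frobenius map

**Theorem 6.1.** *Let $\mathfrak o$ be an $F$-stable orbit. There is an integer $s_0\ge1$ with the following property. If $s,s'\geq1$ and $s\equiv s'\pmod{s_0}$, then $F^s$ and $F^{s'}$ stabilize the same cells of $\mathcal S_{\mathfrak o}$, and for each such cell $\mathbf c$ we have*

$$\operatorname{Rep}^{\mathbf c}_k(G^{F^s})\simeq\operatorname{Rep}^{\mathbf c}_k(G^{F^{s'}}).$$

*In particular, the simple objects of $\operatorname{Rep}_{\mathfrak o}(G^{F^s})$ and of $\operatorname{Rep}_{\mathfrak o}(G^{F^{s'}})$ are in a bijection which preserves cells.*

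The autoequivalence attached to $F^s$ is $\sigma^s$. Choose $s_1$ such that $\sigma^{s_1}$ fixes every cell. We show that $\sigma^{s_1}$ has finite order, up to monoidal isomorphism, on each $\mathcal S_{\mathbf c}$.

The category $\mathcal S_{\mathbf c}$ is finitary. Choose bases of the Hom spaces between its indecomposable objects, and decompositions of their tensor products and of the unit. Then the monoidal category, together with the monoidal functor $\sigma^{s_1}$, is described by finitely many structure constants. These lie in a finite subfield $k_0$ of $k$.

A monoidal autoequivalence defined over $k_0$ is determined up to isomorphism by finitely many data. These are the images of the indecomposable objects, the images of the basis morphisms, and the structure isomorphisms for the unit and for pairs of indecomposable objects. Each ranges over a finite set. So such autoequivalences form a finite group up to isomorphism, which proves the claim.

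There are finitely many cells. Hence some multiple $s_0$ of $s_1$ has $\sigma^{s_0}\cong\mathrm{id}$ on every $\mathcal S_{\mathbf c}$. If $s\equiv s'\pmod{s_0}$, the autoequivalences $\phi$ attached to $F^s$ and $F^{s'}$ are then isomorphic on $\mathcal S_{\mathbf c}$, hence on $\mathcal A$. The theorem follows from 5.2, 1.6 and 5.4.

**6.2.** In general one cannot take $s_0=1$, even for a split group and the trivial orbit. For $\ell=3$ and $q$ prime to $3$, the unipotent blocks of $SL_3(q)$ have five simple modules if $q\equiv1\pmod3$, and three if $q\equiv2\pmod 3$ (see [KT]). By 5.4, this difference is accounted for entirely by the action of Frobenius on the categories $\mathcal J_{\mathbf c}$.
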